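\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fd}{\mathfrak d}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\eps}{\varepsilon}
\newcommand{\vhi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[Nonergodic Flows with Algebraic Periods]
{Nonergodic Translation Flows with Algebraic Periods}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{37E05, 37E35, 32G15, 37A25, 11J70}
\keywords{Abelian differentials, interval exchanges, unique ergodicity,
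algebraic periods, slow divergence}
\begin{abstract}
We construct minimal translation flows, and minimal interval exchanges,
that are not ergodic although all of their parameters are algebraic
numbers. The parameters can be taken in any real biquadratic field.
By a theorem of Boshernitzan, they cannot be taken in a quadratic field.
\end{abstract}
\maketitle

\section{Introduction}
A \emph{translation surface} $(X,\omega)$ consists of a closed Riemann
surface together with a nonzero holomorphic $1$-form. Its \emph{vertical
flow} runs at unit speed along the leaves of $\Re\omega=0$ and preserves
area. We say that $(X,\omega)$ is \emph{defined over} a field $K\subset\R$
if the integrals of $\Re\omega$ and $\Im\omega$ along all closed curves,
and along all paths between zeroes of $\omega$, belong to $K$. We shall
show that on a surface defined over a number field the vertical flow can
be minimal without being ergodic.

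\textbf{Diophantine conditions.}
Write $X_t$ for the surface obtained on multiplying $\Re\omega$ by
$e^{t/2}$ and $\Im\omega$ by $e^{-t/2}$, write $\ell(X_t)$ for the least
length of a saddle connection in $X_t$, and put $d(t)=-2\log\ell(X_t)$.
By Masur's criterion \cite{Ma}, a minimal vertical flow is uniquely
ergodic unless $d(t)\to\infty$. Cheung and Eskin \cite{CE1,CE2} proved
that it is also uniquely ergodic when $d(t)\le\eps\log t+C$ for large $t$,
with $\eps$ small enough. They observed that such a bound is a Diophantine
condition on the periods. It says that the horizontal and vertical
components of a saddle connection $\gamma$ satisfy
\begin{equation}\label{eq:dio}
  h(\gamma)\,v(\gamma)\ge c\,(\log v(\gamma))^{-\eps}
\end{equation}
whenever $h(\gamma)$ is small. Their criterion was strengthened by
Trevi\~no \cite{Tr} and by Chaika and Trevi\~no \cite{CT}.

\textbf{Algebraic periods.}
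A Diophantine condition raises the question of whether algebraic numbers
satisfy it. On a torus, Lang's conjectural refinement of Roth's theorem
\cite{La} predicts (\ref{eq:dio}) for every irrational algebraic slope and
every $\eps>1$. In higher genus one may ask, more modestly, whether a
minimal flow with algebraic periods must be uniquely ergodic.

Boshernitzan \cite{Bo} proved that a minimal interval exchange is uniquely
ergodic if its lengths span a two-dimensional vector space over $\Q$, so
the answer is yes for quadratic fields. (See also \cite{BC}.) It is also
yes for the invariant foliations of pseudo-Anosov maps \cite{Th} and for
minimal directions on lattice surfaces \cite{Ve2}. On the other side,
minimal flows that are not uniquely ergodic have been constructed many
times, from \cite{Ve1,Sa,KN,Ke} to \cite{MS,CM} and, recently, \cite{WY}.
These constructions obtain the parameters as limits. To our knowledge,
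none has been shown to yield an example in which all the parameters,
including the direction, are algebraic. Our main result is that the answer
to the question is no.

\begin{theorem}\label{thm:main}
Let $K\subset\R$ be a totally real number field that properly contains a
quadratic field, and let $r\ge2$. There is a translation surface defined
over $K$ whose vertical flow is minimal, has no saddle connections, and
has at least $r$ ergodic components with respect to area.
\end{theorem}

The flow comes with a cross section whose lengths lie in $K$. Thus we
obtain, for example, the following.

\begin{theorem}\label{thm:iet}
There is a minimal interval exchange transformation, with all lengths in
$\Q(\sqrt2,\sqrt5)$, for which Lebesgue measure is not ergodic.
\end{theorem}

\textbf{Remark.}
The least degree of a field in which this happens is therefore $3$ or $4$.
We do not know whether there are cubic examples. We make no attempt to
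keep the genus small, and the lengths in our examples are not rationally
independent.

The Teichm\"uller geodesics of these surfaces diverge, and we can say how
far they go. In particular, (\ref{eq:dio}) fails for every $\eps$, so the
analogue of Lang's conjecture for translation surfaces is false.

\begin{theorem}\label{thm:rate}
The surface in Theorem~\ref{thm:main} can be chosen so that
$$0<\limsup_{t\to\infty}\frac{d(t)}{\sqrt t}<\infty.$$
\end{theorem}

The proof exhibits a vector of algebraic numbers whose expansion, under a
continued fraction algorithm for interval exchanges, is known exactly and
has geometrically growing partial quotients. It starts from a simple
identity. If $\rho$ and $\eta$ are units of $K$ and
\begin{equation}\label{eq:ck}
  c_k=\rho^{-k}\eta^{-k(k+1)/2},
\end{equation}
then
\begin{equation}\label{eq:model}
  c_{k-1}=(\rho\eta^k-\rho^{-1}\eta^{-k-1})\,c_k+c_{k+1}.
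\end{equation}
This resembles the Euclidean algorithm, except that the partial quotients
are not rational integers. When $\eta$ is quadratic and $\rho$ dominates
its conjugates and their inverses, quotients of this kind can be produced
by twisting several cylinders at once, each a whole number of times. The
height of each cylinder is then the sum of an infinite series, which has
no reason to be algebraic. The main step is to replace (\ref{eq:model}) by
a matrix recurrence for which all of these series telescope.

Several ingredients are borrowed. The surfaces and their twists are those
of Thurston \cite{Th}, Veech \cite{Ve2} and Penner \cite{Pe}. Nonergodicity
comes from joining copies of a surface so that the exchange between them
is summable, as in \cite{Ve1} and \cite{MS}. The use of lattice points in
a cone to turn a dominant eigenvalue into a nonnegative integer matrix is
due to Lind \cite{Li}; for realization results within Thurston's
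construction, see \cite{LP}.

\emph{Outline.}
In \S\ref{S:Rectangles} we reduce Theorem~\ref{thm:main} to finding a
suitable solution of a linear recurrence. The matrix version of
(\ref{eq:model}) is constructed in \S\ref{S:Telescoping}, which is pure
algebra and does not depend on \S\ref{S:Rectangles}.
Theorems~\ref{thm:main} and~\ref{thm:iet} are proved in
\S\ref{S:Cylinders}, and Theorem~\ref{thm:rate} in \S\ref{S:Rate}.

\section{Rectangles}\label{S:Rectangles}
Let $N$ be a symmetric matrix of nonnegative integers indexed by a finite
set $I$. We always assume that $N$ is \emph{connected}, meaning that the
bipartite graph joining row $i$ to column $j$ whenever $N_{ij}>0$ is
connected.

Given positive vectors $a,b\in\R^I$, take $N_{ij}$ copies of the rectangle
$[0,b_j]\times[0,a_i]$, and say that they lie in row $i$ and column $j$.
Fix a cyclic order on each row and on each column. Glue the right side of
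each rectangle $s$ to the left side of its successor $s^\to$ in the row,
and its top to the bottom of its successor $s^\uparrow$ in the column.
This gives a connected surface $X(a,b)$, in which row $i$ is a cylinder of
height $a_i$ and circumference $(Nb)_i$. We equip it with the form
$\omega=(1+\sqrt{-1})\,dz$, so that the vertical flow follows the lines of
slope one in the rectangles. If $a$ and $b$ have entries in $K$, then
$X(a,b)$ is defined over $K$.

The left and bottom sides of the rectangles form a cross section. Using
$\Re\omega$ to parametrize it, we identify it with
$$\Sigma(a,b)=\bigsqcup_s\ \{s\}\times[-a_i,b_j),$$
where $i$ and $j$ are the row and column of $s$. We call
$\{s\}\times[-a_i,0)$ a \emph{left side of index $i$}, and
$\{s\}\times[0,b_j)$ a \emph{bottom side of index $j$}. The return map is
the interval exchange
$$T_{a,b}(s,x)=\begin{cases}
  (s^\to,\ x-b_j)&\text{if }x\ge b_j-a_i,\\
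  (s^\uparrow,\ x+a_i)&\text{if }x<b_j-a_i.\end{cases}$$
Its inverse is a translation on each side.

\begin{lemma}\label{lem:induce}
Suppose $a_i=n_i(Nb)_i+\tilde a_i$ for all $i$, where $\tilde a_i>0$ and
the $n_i$ are positive integers. Then $T_{\tilde a,b}$ is the first return
map of $T_{a,b}$ to $\Sigma(\tilde a,b)$. A return to a left side takes
one step. If $s$ lies in row $i$, the points that return to the bottom side
of $s^\uparrow$ travel together, and on the way they pass $n_i$ times
through each left side in row $i$. These excursions cover the complement
of $\Sigma(\tilde a,b)$.
\end{lemma}
\begin{proof}
Let $(s,x)\in\Sigma(\tilde a,b)$. If $x\ge b_j-\tilde a_i$, the two maps
agree at this point. Otherwise,
$$-a_i\le x-n_i(Nb)_i<b_j-a_i.$$
By the first inequality, the orbit goes $n_i$ times around the row and
reaches $(s,x-n_i(Nb)_i)$. Meanwhile its coordinate is at most
$x-b_j<-\tilde a_i$, so it stays outside $\Sigma(\tilde a,b)$. By the
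second inequality, it next moves to $(s^\uparrow,x+\tilde a_i)$. The
excursions meet each left side in row $i$ in disjoint half-open intervals
of total length $n_i(Nb)_i=a_i-\tilde a_i$, which proves the last claim.
\end{proof}

The same statement holds with rows and columns interchanged.

\begin{definition}\label{def:expansion}
An \emph{expansion} consists of a matrix $N$ as above, positive integers
$n_i(k)$ and positive numbers $w_i(k)$, defined for $i\in I$ and all large
$k$, such that $w_i(k)\to0$ and
\begin{equation}\label{eq:expansion}
  w_i(k-1)=n_i(k)\sum_jN_{ij}w_j(k)+w_i(k+1).
\end{equation}
\end{definition}

Given an expansion and a large $k_0$, let $X=X(w(k_0),w(k_0+1))$ and let
$T$ be its interval exchange. Applying Lemma~\ref{lem:induce} alternately
to rows and columns, we obtain cross sections
$\Sigma_{k_0}\supset\Sigma_{k_0+1}\supset\cdots$. Here $\Sigma_k$ is made
of sides of \emph{generations} $k$ and $k+1$, where a side of generation
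$k$ and index $i$ has length $w_i(k)$. It is a left side when $k-k_0$ is
even, and a bottom side otherwise.

Each side of $\Sigma_k$ is the top floor of a \emph{tower of level $k$}.
The other floors are its successive preimages under $T$, up to but not
including the first one that lies in $\Sigma_k$. By
Lemma~\ref{lem:induce}, the floors of the towers of level $k$ are intervals
that partition $\Sigma_{k_0}$, each contained in a side of $\Sigma_{k_0}$.

\begin{lemma}\label{lem:minimal}
There is a constant $k_1$ such that every tower of level $k+k_1$ has a
floor in every side of $\Sigma_k$. The map $T$ and the vertical flow are
minimal, and no vertical segment joins two corners of rectangles.
\end{lemma}
\begin{proof}
Draw an arrow from the bottom side of $s^\uparrow$ to each left side in
the row of $s$, and from the left side of $s^\to$ to each bottom side in
the column of $s$. Since $N$ is connected, this directed graph is strongly
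connected. By Lemma~\ref{lem:induce}, the tower of level $k+2$ under a side
has a floor in the corresponding side of $\Sigma_k$, and a floor in each
side of $\Sigma_k$ to which that side points. The first assertion follows.

Hence every orbit of $T$ meets every floor of every tower, and so is
dense. Also, the least number of floors in a tower of level $k$ tends to
infinity. A vertical segment between corners would give an orbit segment
of $T$ leading from a point $(s_1,0)$ to a point $(s_2,0)$. These points
lie in every $\Sigma_k$, so the towers under the bottom side of $s_2$
would have a bounded number of floors, a contradiction.
\end{proof}

\begin{proposition}\label{prop:nonergodic}
Suppose that the index set of an expansion is divided into nonempty
classes $I_1,\dots,I_r$. Write $i\not\sim j$ if $i$ and $j$ lie in
different classes, and put
$$\eps_k=\max_i\frac{\sum_{j\not\sim i}N_{ij}w_j(k)}{\sum_jN_{ij}w_j(k)}.$$
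If $\sum_{k>k_0}\eps_k<1/r$, then $T$ and the vertical flow on $X$ have at
least $r$ ergodic components with respect to Lebesgue measure.
\end{proposition}
\begin{proof}
Fix a class $I_p$ and a level $l>k_0$. Let $\vhi_l$ be the indicator
function of the union of those towers of level $l$ whose top side has
index in $I_p$. By Lemma~\ref{lem:induce} and downward induction on $k$,
the average of $\vhi_l$ over a side of generation $k\le l+1$ depends only
on the index $i$ of the side. Call this average $\theta_i(k)$. Then
$\theta_i(l)=\theta_i(l+1)=1_{I_p}(i)$, and the numbers
$\theta_i(k)w_i(k)$ satisfy (\ref{eq:expansion}) for $k_0<k\le l$.

Thus $\theta_i(k-1)$ is a convex combination of $\theta_i(k+1)$ and the
$\theta_j(k)$, in which the indices $j\not\sim i$ have total weight at
most $\eps_k$. It follows that
\begin{equation}\label{eq:close}
  |\theta_i(k_0)-1_{I_p}(i)|\le\sum_{k>k_0}\eps_k.
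\end{equation}

We have $\vhi_l\circ T=\vhi_l$ outside $\Sigma_l$, and the measure of
$\Sigma_l$ tends to zero. So a weak limit point $\psi_p$ of the $\vhi_l$
in $L^2$ is $T$-invariant. Choose one side of generation $k_0$ from each
class. By (\ref{eq:close}), the averages of $\psi_1,\dots,\psi_r$ over
these sides form a matrix whose entries differ from those of the identity
by less than $1/r$. Such a matrix is invertible, so the $\psi_p$ are
linearly independent.
\end{proof}

\section{Telescoping Sums}\label{S:Telescoping}
Let $K$ be as in Theorem~\ref{thm:main}, let $F\subset K$ be a quadratic
field, and let $\fo$ be the ring of integers of $F$. Note that $\fo$ is
dense in $\R$.

\emph{Convention.} From now on a prime denotes Galois conjugation in $F$,
applied entry by entry to a matrix.

Fix a unit $\eta>1$ of $\fo$ with $\eta'=\eta^{-1}$. Let $\rho$ be a
positive unit of $K$, to be chosen in \S\ref{S:Cylinders}, and define
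$c_k$ by (\ref{eq:ck}), so that $c_{k-1}/c_k=\rho\eta^k$. To a Laurent
polynomial $f=\sum f_jz^j$ over $K$ we attach the sequence
$$f[k]=\sum_jf_jc_{k+j}\in K.$$
It tends to zero. If $f$ is a polynomial and $f(0)\ne0$, then
$f[k]\sim f(0)c_k$. Define three operators by
$$Lf=(z^{-1}-z)f(z),\qquad Uf=z^{-1}f(z/\eta),\qquad Df=zf(\eta z).$$
Checking on monomials, we find that
\begin{equation}\label{eq:operators}
\begin{gathered}
  (Lf)[k]=f[k-1]-f[k+1],\\
  (Uf)[k]=\rho\eta^kf[k],\qquad (Df)[k]=\rho^{-1}\eta^{-k-1}f[k].
\end{gathered}
\end{equation}
The operators do not involve $\rho$. This will allow us to choose $\rho$
after all the matrices of this section have been fixed. Let
$$P(z)=(z^2-\eta^2)(z^2-\eta^{-2})\in\Z[z].$$
If $P$ divides $f$, then $Uf$ and $Df$ vanish at $z=\pm1$.

\begin{lemma}\label{lem:telescope}
Let $f\in K[z]$ be divisible by $P$, and let
$n(k)=\xi\eta^k+\delta+\xi'\eta^{-k}$ with $\xi\in F$ and $\delta\in\Z$.
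Assume that either $\delta=0$ or $f(1)=f(-1)=0$. Then for every $k$,
$$n(k+1)f[k+1]+n(k+3)f[k+3]+\cdots\ \in K.$$
\end{lemma}
\begin{proof}
By (\ref{eq:operators}), $n(k)f[k]=g[k]$, where
$g=\xi\rho^{-1}Uf+\delta f+\xi'\rho\eta Df$. Since $g(\pm1)=0$, we have
$g=Lw$ for a Laurent polynomial $w$ over $K$. The series telescopes to
$w[k]$.
\end{proof}

The recurrence (\ref{eq:model}) corresponds to the polynomial $1$, which
is not divisible by $P$. We use instead the column vector
$$y=(y_1,\dots,y_7)^T=(P,zP,\dots,z^6P)^T.$$
We shall find two recurrences for $y$. The first has symmetric
coefficients and the second has leading coefficient one. Then we combine
them.

\begin{lemma}\label{lem:symmetric}
There are symmetric $7\times7$ matrices $J,A_+,A_0,A_-$ over $F$ such that
$A_+$ and $A_-'$ are positive definite and
\begin{equation}\label{eq:symmetric}
  J\,Ly=A_+Uy+A_0y+A_-Dy.
\end{equation}
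\end{lemma}
\begin{proof}
Let $Y_m$ be the span of $y_1,\dots,y_m$ over $F$. We identify a symmetric
$7\times7$ matrix $A$ with the symmetric polynomial
$y(z)^TAy(\zeta)\in Y_7\otimes Y_7$.

Let $\theta$ be a large negative power of $\eta$, so that $\theta$ is
small and $\theta'$ is large, and put
$$H_+=\begin{pmatrix}2&-\theta\eta^2&1\\
   -\theta\eta^2&\eta^4&-2\theta\eta^2\\ 1&-2\theta\eta^2&2\end{pmatrix},
\qquad
  H_-=\begin{pmatrix}2\theta&-2\eta^2&\theta\\
   -2\eta^2&\theta\eta^4&-\eta^2\\ \theta&-\eta^2&2\theta\end{pmatrix}.$$
Then $H_+$ and $H_-'$ are positive definite. The second row of $H_-$ is
$-\eta^2$ times the first row of $H_+$, and the third row of $H_-$ is
$-\eta^{-2}$ times the second row of $H_+$.

Evaluation at the six points
$\eta^{-2},1,\eta^2,-\eta^{-2},-1,-\eta^2$ is an isomorphism $Y_6\to F^6$,
since none of them is a root of $P$. Let
$a_\pm(z,\zeta)\in Y_6\otimes Y_6$ be the symmetric polynomial whose
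values at pairs of these points form the block diagonal matrix
$\operatorname{diag}(H_\pm,H_\pm)$. Put
$$g(z,\zeta)=z^{-1}a_+(z/\eta,\zeta)+z\,a_-(\eta z,\zeta).$$
The two relations between rows say that $g$ vanishes at $z=\pm\eta^{-1}$
and at $z=\pm\eta$. Hence $zg$ is a polynomial divisible by
$P(z)P(\zeta)$. Now define
\begin{gather*}
  A_+=(1+\eta z\zeta)\,a_+,\qquad A_-=(1+\eta^{-1}z\zeta)\,a_-,\\
  J=z\zeta\,\frac{g(z,\zeta)-g(\zeta,z)}{\zeta-z},\qquad
  A_0=(z^{-1}-z)J-(1+z\zeta)\,g.
\end{gather*}

The Bezoutian $J$ is a symmetric polynomial, of degree at most $10$ in
each variable and divisible by $P(z)P(\zeta)$. So it lies in
$Y_7\otimes Y_7$. From
$$(z^{-1}-z)-(\zeta^{-1}-\zeta)=\frac{(\zeta-z)(1+z\zeta)}{z\zeta}$$
we see that $A_0$ is symmetric. As a function of $\zeta$ it is a
combination of $y_1(\zeta),\dots,y_7(\zeta)$, so it too lies in
$Y_7\otimes Y_7$. Since
$$(1+z\zeta)\,g=z^{-1}A_+(z/\eta,\zeta)+zA_-(\eta z,\zeta),$$
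comparing the coefficients of the $y_i(\zeta)$ in the definition of $A_0$
gives (\ref{eq:symmetric}).

Finally, the matrix $A_+$ is the sum of a positive definite block on the
indices $1,\dots,6$ and a positive definite block on the indices
$2,\dots,7$. Therefore it is positive definite. The same applies to
$A_-'$.
\end{proof}

\begin{lemma}\label{lem:monic}
There are $7\times7$ matrices $C_+,C_0,C_-$ over $\fo$ such that only the
first row of $C_+$ is nonzero and
\begin{equation}\label{eq:monic}
  Ly=C_+Uy+C_0y+C_-Dy.
\end{equation}
\end{lemma}
\begin{proof}
For $2\le i\le6$ we have $Ly_i=y_{i-1}-y_{i+1}$. For the other two rows,
\begin{align*}
  Ly_1-U\bigl(P(z)P(\eta z)\bigr)
     &=P(z)\cdot z^{-1}\bigl(1-z^2-P(z/\eta)\bigr),\\
  Ly_7+\eta^{-6}D\bigl(z^2P(z)P(z/\eta)\bigr)
     &=P(z)\cdot\bigl(z^5-z^7+\eta^{-4}z^3P(\eta z)\bigr).
\end{align*}
As $P$ is monic and $P(0)=1$, each right side is $P$ times a polynomial
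over $\fo$ of degree at most $6$. So are the arguments of $U$ and $D$.
\end{proof}

Let $\by\in\Z[z]^{14}$ be the vector $y$ followed by seven zeroes, and let
$e_1,\dots,e_{14}$ be the standard basis.

\begin{proposition}\label{prop:system}
There is a symmetric positive definite $14\times14$ matrix $M_+$ over
$\fo$ with the following property. One can find a vector
$\bx\in\fo[z]^{14}$ and symmetric matrices $M_0,M_-,B$ over $\fo$, with
$B$ as close as we like to $e_1e_1^T/(M_+)_{11}$, such that
\begin{enumerate}
  \item[(i)] $L\bx=M_+U\by+M_0\by+M_-D\by$ and $B\bx=\by$,
  \item[(ii)] $M_-'$ is positive definite, and
  \item[(iii)] the upper left $7\times7$ blocks of $M_+,M_0,M_-$ and the
    lower right $7\times7$ block of $B$ are divisible by the discriminant
    of $K$.
\end{enumerate}
\end{proposition}
\begin{proof}
Multiplying by a positive integer, we may assume that the matrices of
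Lemma~\ref{lem:symmetric} have entries in $\fo$ divisible by the
discriminant. Comparing coefficients of $z^{-1}$ in (\ref{eq:symmetric})
gives $J_{11}=(A_+)_{11}>0$.

Let $\tau$ be a power of $\eta$ and let
$\Delta=\operatorname{diag}(1,\tau,\dots,\tau)\in GL_7(\fo)$. Put
$$\bx=\begin{pmatrix}Jy\\ \Delta y\end{pmatrix},\qquad
  M_*=\begin{pmatrix}A_*&(\Delta C_*)^T\\ \Delta C_*&m_*\,\mathrm{Id}
      \end{pmatrix}\quad\text{for }*\in\{+,0,-\}.$$
Here $m_0=0$, and $m_+,m_-$ are integers large enough to make $M_+$ and
$M_-'$ positive definite. Since $\Delta C_+=C_+$, we can choose $M_+$
independently of $\tau$. The first equation in (i) is
(\ref{eq:symmetric}) together with (\ref{eq:monic}).

Let $S$ be the $7\times7$ matrix whose only nonzero entry is
$S_{11}=\kappa\in\fo$, and put
$$B=\begin{pmatrix}S&(\mathrm{Id}-SJ)\Delta^{-1}\\
   \Delta^{-1}(\mathrm{Id}-JS)&\Delta^{-1}(JSJ-J)\Delta^{-1}
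   \end{pmatrix}.$$
Then $B$ is symmetric, $B\bx=\by$, and (iii) holds. For bounded $\kappa$,
every entry of $B$ other than $B_{11}=\kappa$ is $O(|1-\kappa J_{11}|)$ or
$O(1/\tau)$. It remains to take $\tau$ large and $\kappa$ close to
$1/J_{11}=1/(M_+)_{11}$.
\end{proof}

\section{Cylinders}\label{S:Cylinders}
By (\ref{eq:operators}), Proposition~\ref{prop:system} gives
\begin{equation}\label{eq:matrix}
  \bx[k-1]=M(k)B\,\bx[k]+\bx[k+1],
\end{equation}
where
$$M(k)=\rho\eta^kM_++M_0+\rho^{-1}\eta^{-k-1}M_-.$$
To turn this into an expansion, we shall write $M(k)$ as a sum of integer
multiples of rank one operators, one for each cylinder.

Let $V=\bigoplus_\sigma\R^{14}$, where $\sigma$ runs over the embeddings
$K\to\R$, and give $V$ the standard inner product. We call the inclusion
$K\subset\R$, and the corresponding summand, \emph{principal}. Embed
$K^{14}$ diagonally in $V$. A symmetric matrix $A$ over $K$ acts on $V$ as
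the self-adjoint operator with blocks $\sigma(A)$. For $\beta\in V$, write
$\beta\otimes\beta$ for the operator $u\mapsto\langle\beta,u\rangle\beta$.

Let $\cO$ be the ring of integers of $K$ and $\fd$ its different. Then
$$\Lambda=\cO^7\oplus(\fd^{-1})^7\qquad\text{and}\qquad
  \Lambda^*=(\fd^{-1})^7\oplus\cO^7$$
are dual lattices in $V$. The discriminant lies in $\fd$, so
Proposition~\ref{prop:system}(iii) gives
\begin{equation}\label{eq:integral}
  M(k)\Lambda^*\subset\Lambda,\qquad M_0\Lambda^*\subset\Lambda,\qquad
  B\Lambda\subset\Lambda^*.
\end{equation}

Let $V_0\subset V$ consist of the vectors all of whose components are
orthogonal to $\by(1)$ and $\by(-1)$. It is spanned by vectors of
$\Lambda$. Setting $z=\pm1$ in Proposition~\ref{prop:system}(i) gives
$M_0\by(\pm1)=0$, so the image of $M_0$ lies in $V_0$.

We shall take $\rho$ totally positive. Divide the operator $M(k)$ on $V$
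by the real number $\eta^k$, and let $k\to\infty$. The limit $M_\infty$
has the block $\sigma(\rho)M_+$ if $\sigma$ fixes $F$, and the block
$\sigma(\rho)^{-1}\eta M_-'$ otherwise. Hence $M_\infty$ is positive
definite. Finally, let $\lambda(\beta)$ denote the first coordinate of the
principal component of $\beta\in V$.

\begin{lemma}\label{lem:cone}
The matrices in Proposition~\ref{prop:system} and the unit $\rho$ can be
chosen so that $V$ contains an open convex cone $\cC$ with the following
properties.
\begin{enumerate}
  \item[(a)] $\lambda(\beta)>0$ and $\langle\beta,B\gamma\rangle>0$ for
    all $\beta,\gamma\in\cC$.
  \item[(b)] In the space of self-adjoint operators, $M_\infty$ is an
    interior point of the convex cone generated by the $\beta\otimes\beta$
    with $\beta\in\cC$.
  \item[(c)] $\cC$ meets $V_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\|\beta\|^2=\langle\beta,M_\infty^{-1}\beta\rangle$. For this norm
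the functional $\hat\lambda=(\rho(M_+)_{11})^{-1/2}\lambda$ has norm one.
Let
$$\cC=\{\beta:\hat\lambda(\beta)>\eps\|\beta\|\}.$$

If $0<\eps<(\dim V)^{-1/2}$, then $\cC$ contains a basis $(b_i)$ that is
orthonormal for $\|\cdot\|$, and $M_\infty=\sum b_i\otimes b_i$. Every
self-adjoint operator near $M_\infty$ has the form $\sum Gb_i\otimes Gb_i$
with $G$ near the identity. This gives (b).

The vector $\beta$ with principal component $e_1-e_3$ and all other
components zero lies in $V_0$. For this vector the ratio
$\hat\lambda(\beta)/\|\beta\|$ is positive and depends only on $M_+$. So
we can fix $\eps$, depending only on $M_+$ and $K$, such that (b) and (c)
hold.

Next, choose $M_0,M_-,B$ with $B$ so close to $e_1e_1^T/(M_+)_{11}$ that
\begin{equation}\label{eq:gap}
  \bigl|\rho^{-1}\langle\beta,B\gamma\rangle
     -\hat\lambda(\beta)\hat\lambda(\gamma)\bigr|
     \le\eps^2\|\beta\|\,\|\gamma\|
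\end{equation}
on the principal summand. This condition does not involve $\rho$, since
both sides are proportional to $\rho^{-1}$. On any other summand
$\hat\lambda$ vanishes, and the left side of (\ref{eq:gap}) is at most
$$C\rho^{-1}\max\bigl(\sigma(\rho),\sigma(\rho)^{-1}\bigr)\,
   \|\beta\|\,\|\gamma\|,$$
with $C$ independent of $\rho$.

By Dirichlet's unit theorem there is a totally positive unit $\rho_1$
whose logarithmic embedding is as close in direction as we like to
$([K:\Q]-1,-1,\dots,-1)$. Since $[K:\Q]>2$, we can therefore arrange that
$\rho_1>\sigma(\rho_1)^{\pm1}$ for every nonprincipal $\sigma$. Let $\rho$
be a high power of $\rho_1$. Then (\ref{eq:gap}) holds on each summand,
and hence on $V$ by the Cauchy--Schwarz inequality. This gives (a).
\end{proof}

The choice of $\rho$ is the only step that requires $K\ne F$.

\begin{lemma}\label{lem:digits}
There are vectors $\beta_0,\dots,\beta_m\in\Lambda\cap\cC$ and integer
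sequences
$$n_j(k)=\xi_j\eta^k+\delta_j+\xi_j'\eta^{-k}\qquad
  (\xi_j\in F,\ \delta_j\in\Z)$$
such that, for all $k$,
\begin{equation}\label{eq:digits}
  M(k)=\sum_{j=0}^mn_j(k)\,\beta_j\otimes\beta_j.
\end{equation}
Moreover, $n_0(k)=1$ for all $k$, $\langle\beta_0,B\beta_0\rangle\ge r$,
$\xi_j>0$ for $j\ge1$, and $\beta_j\in V_0$ whenever $\delta_j\ne0$.
\end{lemma}
\begin{proof}
Let $\cS$ be the lattice of self-adjoint operators that map $\Lambda^*$
into $\Lambda$, and let $\cS_0\subset\cS$ consist of those with image in
$V_0$. If $(b_i)$ is a basis of $\Lambda$, then $\cS$ is generated by the
operators $b_i\otimes b_i$ and $(b_i+b_j)\otimes(b_i+b_j)$. A basis of
$\Lambda\cap V_0$ gives generators of $\cS_0$ in the same way. Both bases
can be taken in $\cC$: start with a primitive vector in $\cC$, complete it
to a basis, and add large multiples of it to the other basis vectors.

Choose $\beta_0\in\Lambda\cap V_0\cap\cC$, and replace it by a multiple so
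that $\langle\beta_0,B\beta_0\rangle\ge r$. Then choose
$\beta_1,\dots,\beta_m\in\Lambda\cap\cC$ to include both of the generating
sets above, and also enough vectors for $M_\infty$ to be interior to the
convex cone generated by $\beta_1\otimes\beta_1,\dots,\beta_m\otimes\beta_m$.
This is possible by Lemma~\ref{lem:cone}(b), because the directions of
lattice vectors are dense. Thus
\begin{equation}\label{eq:positive}
  M_\infty=\sum_{j\ge1}t_j\,\beta_j\otimes\beta_j
  \qquad\text{for some real $t_j>0$.}
\end{equation}

The operator $M_0-\beta_0\otimes\beta_0$ belongs to $\cS_0$. So it equals
$\sum_{j\ge1}\delta_j\,\beta_j\otimes\beta_j$, with integers $\delta_j$
that vanish unless $\beta_j\in V_0$. Put $\delta_0=1$ and $\xi_0=0$.

By (\ref{eq:integral}), the sequence $M(k)-M_0$ lies in $\cS$. It
satisfies the recurrence $u_{k+1}=(\eta+\eta^{-1})u_k-u_{k-1}$, which has
integer coefficients. Write its terms for $k=0$ and $k=1$ as integer
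combinations of the $\beta_j\otimes\beta_j$ with $j\ge1$, and extend the
coefficients by the recurrence. We obtain integer sequences
$\xi_j\eta^k+\xi_j'\eta^{-k}$ for which (\ref{eq:digits}) holds. Letting
$k\to\infty$ gives $M_\infty=\sum_{j\ge1}\xi_j\,\beta_j\otimes\beta_j$.

It remains to make the $\xi_j$ positive. Suppose that
$\sum_{j\ge1}q_j\,\beta_j\otimes\beta_j=0$ with $q\in\Z^m$, and that
$\alpha\in\fo$. Adding the integer $q_j(\alpha\eta^k+\alpha'\eta^{-k})$ to
$n_j(k)$ preserves (\ref{eq:digits}) and adds $\alpha q$ to
$(\xi_1,\dots,\xi_m)$. The integer relations $q$ span the space of all
real relations, since the $\beta_j\otimes\beta_j$ lie in a lattice. As
$\fo$ is dense in $\R$, we can bring $(\xi_j)$ as close as we like to the
vector $(t_j)$ of (\ref{eq:positive}).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:iet}]
For $0\le i,j\le m$ put
$$N_{ij}=\langle\beta_i,B\beta_j\rangle,\qquad f_j=\beta_j^T\by\in K[z].$$
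The matrix $N$ is symmetric. Its entries are integers by
(\ref{eq:integral}), and they are positive by Lemma~\ref{lem:cone}(a).
Each $f_j$ is divisible by $P$, satisfies $f_j(0)=\lambda(\beta_j)>0$, and
vanishes at $\pm1$ if $\delta_j\ne0$. Define
\begin{equation}\label{eq:heights}
  w_j(k)=n_j(k+1)f_j[k+1]+n_j(k+3)f_j[k+3]+\cdots.
\end{equation}
By Lemma~\ref{lem:telescope}, $w_j(k)\in K$. For large $k$ the numbers
$n_j(k)$, $f_j[k]$ and $w_j(k)$ are positive, and
\begin{equation}\label{eq:sizes}
  f_j[k]\asymp c_k,\qquad w_0(k)\asymp c_{k+1},\qquad
  w_j(k)\asymp c_k\ \text{ for }j\ge1.
\end{equation}

Let $u(k)\in V$ have principal component $\bx[k]$ and all other components
zero. Since $B\bx=\by$, we have $\langle\beta_j,Bu(k)\rangle=f_j[k]$. So
(\ref{eq:matrix}) and (\ref{eq:digits}) give
$$u(k-1)-u(k+1)=\sum_jn_j(k)f_j[k]\,\beta_j.$$
As $u(k)\to0$, summing gives $u(k)=\sum_jw_j(k)\beta_j$. Therefore
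\begin{equation}\label{eq:circumference}
  \sum_jN_{ij}w_j(k)=\langle\beta_i,Bu(k)\rangle=f_i[k].
\end{equation}
Together with (\ref{eq:heights}), this shows that $(N,n,w)$ is an
expansion.

Now we join $r$ copies of it through the index $0$. On
$\{0,\dots,m\}\times\{1,\dots,r\}$ define a symmetric matrix by
$$\tilde N_{(i,p),(j,q)}=\begin{cases}
  N_{ij}&\text{if $p=q$ and $(i,j)\ne(0,0)$,}\\
  N_{00}-r+1&\text{if $p=q$ and $i=j=0$,}\\
  1&\text{if $p\ne q$ and $i=j=0$,}\\
  0&\text{otherwise.}\end{cases}$$
This matrix is connected. Put $n_{(i,p)}=n_i$ and $w_{(i,p)}=w_i$. Since
$\sum_q\tilde N_{(i,p),(j,q)}=N_{ij}$, we again have an expansion. Take
the $r$ copies as the classes in Proposition~\ref{prop:nonergodic}. By
(\ref{eq:circumference}) and (\ref{eq:sizes}),
$$\eps_k=(r-1)\frac{w_0(k)}{f_0[k]}=O(\eta^{-k}),$$
so the proposition applies once $k_0$ is large.

The resulting surface is defined over $K$, and the lengths of its interval
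exchange lie in $K$. By Lemma~\ref{lem:minimal}, the flow and the exchange
are minimal and there is no vertical saddle connection. Both have at least
$r$ ergodic components.
\end{proof}

\section{Rate of Divergence}\label{S:Rate}
Let $X$ be the surface just constructed. The implied constants below
depend only on $X$.

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
We begin with the upper bound. By (\ref{eq:sizes}), the sides of
$\Sigma_k$ have length $O(c_k)$, so some tower of level $k$ has
$\gtrsim1/c_k$ floors. By Lemma~\ref{lem:minimal}, every tower of level
$k+k_1$ has at least as many. The sides of $\Sigma_{k+k_1}$ have length
$\gtrsim c_{k+k_1+2}$.

The vertical leaves through a corner divide a neighborhood of it into
sectors of angle $\pi$. One side of $\Sigma_{k+k_1}$ issues from the
corner into each sector, sloping upward with respect to $\omega$. A
trajectory crosses $\Sigma_{k_0}$ a bounded number of times in unit time.
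So for large $k$ the interior of each such side can be flowed downward for
a time $\gtrsim1/c_k$ without meeting a corner. Applying this at the upper
endpoint of a saddle connection $\gamma$, which is not vertical, we find
that
$$h(\gamma)\gtrsim c_{k+k_1+2}\qquad\text{or}\qquad
  v(\gamma)\gtrsim1/c_k.$$
Given a large $t$, choose $k$ with $1/c_{k-1}<e^{t/2}\le1/c_k$. Then
$k\asymp\sqrt t$, and
$$\ell(X_t)\gtrsim c_{k+k_1+2}/c_{k-1}\gtrsim\eta^{-(k_1+3)k}.$$
Hence $d(t)=O(\sqrt t)$.

For the lower bound, take a large $k$ such that the sides of generation
$k-1$ are left sides, and consider a row of index $(i,p)$ with $i\ge1$.
Its left sides in $\Sigma_{k-1}$ have length $\asymp c_{k-1}$, so the
towers under them have $O(1/c_{k-1})$ floors. Under the return map to
$\Sigma_{k-1}$, the midpoint of one of these sides goes once around the
row and comes back displaced by $f_i[k]\asymp c_k$.

Close up this trajectory along the side. We get a closed curve whose
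horizontal variation is $O(c_k)$ and whose vertical variation is
$O(1/c_{k-1})$. Its period is nonzero, so it is homotopically nontrivial,
and in every $X_t$ it is at least as long as some saddle connection. At
the time $t$ given by $e^{-t}=c_{k-1}c_k$, we therefore have
$$\ell(X_t)^2\lesssim c_k/c_{k-1}\lesssim\eta^{-k}.$$
Since $t=k^2\log\eta+O(k)$, it follows that
$\limsup d(t)/\sqrt t\ge\sqrt{\log\eta}$.
\end{proof}

\end{document}
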